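\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathbb L}\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}\newcommand{\fo}{\mathfrak o}
\newcommand{\fO}{\mathfrak O}\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\len}{length}\DeclareMathOperator{\lct}{lct}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\title{The exact order of $p$-adic approximation of a subvariety\\
by points of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a proper closed subscheme of a geometrically simple abelian variety
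of dimension $g$ over a number field. We determine an integer $\mu$ such that,
for every large prime $p$, all but finitely many unramified torsion points are
at $p$-adic distance at least $p^{-\mu}$ from $X$, and infinitely many are at
distance exactly $p^{-\mu}$. This integer is read off from the complex jet
schemes of $X$. It is $\lceil g/c\rceil-1$ if $X$ is smooth of codimension $c$,
and $g-1$ if $X$ is a theta divisor. No assumption is made on the type of the
reduction at $p$.
\end{abstract}

\section{Introduction}

Let $X$ be a closed subvariety of an abelian variety $A$ over $\C_p$. Tate and
Voloch \cite{TV} conjectured that the torsion points outside $X$ stay at a
distance at least $M_X>0$ from $X$. When $A$ is defined over $\overline\Q_p$,
this is known by work of Hrushovski and Scanlon \cite{Hr,Sc}. If $A$ and $X$ come
from a number field, one wants to know how close torsion points really get, and
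how the answer varies with $p$. Global questions of this kind go back to
\cite{TV}; see the last section of Voloch's survey \cite{Vo}. For a curve in its
Jacobian, R\"ossler \cite{Ro1} obtained an explicit bound $p^{-H}$, with $H$
exponential in a power of $p$. His starting point is the theorem of Raynaud
\cite{Ra}, made quantitative by Buium \cite{Bu}, that only finitely many torsion
points of order prime to $p$ lie on the curve modulo $p^2$.

In higher dimension, the known analogues of Raynaud's theorem assert that the
torsion points lying on $X$ modulo $p^n$ have non-dense reductions in $X$. When
$X$ has trivial stabilizer, this holds for some $n$ by R\"ossler \cite{Ro2}, and
for $n=2$ by Scarponi \cite{Sp} if $X$ is smooth and $p$ is large. Here we
compute the dimension of this locus for every $n$, when $A$ is simple and $p$ is
large. In particular we find the exact power of $p$ at which it becomes finite.

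The idea is as follows. Modulo $p^n$, the torsion points of order prime to $p$
lie in a group of dimension $g$ inside a group of dimension $ng$, and we must
show that this subgroup meets the points of $X$ properly. A direct tangent space
computation fails, because the maps involved are inseparable to various degrees.
We therefore consider $m$ successive Frobenius conjugates of a point at once, as
is done for a different purpose in \cite{Hr,Sc}. The inseparability then costs an
amount independent of $m$, while Ax's theorem on analytic subgroups, applied in
the limit $p\to\infty$, bounds the contribution of each conjugate. Letting $m$
grow removes the error.

We now give the precise statements.

Let $A$ be an abelian variety of dimension $g\geqslant1$ over a number field $K$
and let $X\subsetneq A$ be a non-empty closed subscheme. Extend $A$ to an abelian
scheme over $\cO=\cO_K[1/N]$, and $X$ to a closed subscheme of it. We take $N$
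even and divisible by the discriminant of $K$. For a prime $p\nmid N$, put
$k=\overline\F_p$, $W=W(k)$ and $W_n=W/p^n$, and choose a homomorphism
$\cO\to W$. Statements made ``for large $p$'' hold for all such homomorphisms.
For $P\in A(W)$, put
\[
v_p(P,X)=\sup\{n\geqslant0: P\bmod p^n\in X(W_n)\},\qquad d_p(P,X)=p^{-v_p(P,X)}.
\]
The group $A(W)$ contains every point of $A(\C_p)$ of finite order prime to $p$.

Let $J_n(X)$ be the jet scheme whose complex points are $X(\C[\e]/\e^n)$. Put
$\ell_0(X)=0$ and
\[
\ell_n(X)=ng-\dim J_n(X),\qquad \mu(X)=\max\{n\geqslant0:\ell_n(X)<g\}.
\]
The sequence $\ell_n$ is non-decreasing. By Musta\c t\u a's theorem \cite{Mu},
$\inf_n\ell_n/n$ is the log canonical threshold $\lct(A,X)>0$. Hence
$\mu(X)<g/\lct(A,X)$.

\begin{theor}\label{main}
Suppose that $A$ is geometrically simple. For large $p$, the inequality
\[
d_p(T,X)\geqslant p^{-\mu(X)}
\]
holds for all but finitely many torsion points $T\in A(W)$. It is an equality for
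infinitely many $T$ of order prime to $p$.
\end{theor}

Theorem \ref{main} comes from a dimension formula, in which $A$ need not be
simple. Let $g'$ be the largest dimension of a proper abelian subvariety of
$A_{\overline K}$. For $y\in A(k)$, the class of $p^{n-1}\tilde y$ modulo $p^n$
does not depend on the lift $\tilde y\in A(W)$. For $a\in A(W)$, put
\[
Z_n(a)=\{y\in A(k): a+p^{n-1}\tilde y\bmod p^n\in X(W_n)\}.
\]
This is a closed subset of $A_k$ (see \S\ref{limit}).

\begin{theor}\label{dim}
Fix $n\geqslant1$ and write $\ell_n=\ell_n(X)$. For large $p$ and all
$a\in A(W)$, the following hold.
\begin{itemize}
\item[\rm(a)] $\dim Z_n(a)\leqslant\max(g-\ell_n,g')$.
\item[\rm(b)] If $g-\ell_n\geqslant g'$, then $Z_n(a)$ is non-empty, of dimension
$g-\ell_n$.
\item[\rm(c)] If $g-\ell_n>g'$, then the reductions of the points $T$ of order
prime to $p$ with $v_p(T,X)\geqslant n$ have a Zariski closure of dimension
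$g-\ell_n$.
\end{itemize}
\end{theor}

The term $g'$ is needed in (a), since $X$ may contain an abelian subvariety.

{\it The smooth case.} If $X$ is smooth of codimension $c$, then $\ell_n=nc$. So
for $A$ geometrically simple and $p$ large, the torsion points of $A(W)$ lying on
$X$ modulo $p^n$ are finite in number if and only if $nc\geqslant g$. Thus
Raynaud's finiteness modulo $p^2$ holds exactly when $\dim X\leqslant g/2$.

{\it What is not proved.} The bound beyond which $p$ is large comes from a
compactness argument and is not explicit. We do not treat ramified torsion
points. Nor do we estimate the distance from $X$ to the finitely many exceptional
points. For the constant $M_X$ itself, we therefore obtain only
$M_X\leqslant p^{-\mu(X)}$. Already when $X$ is one point of infinite order,
bounding $v_p(T,X)$ for all $T$ independently of $p$ is a problem of Wieferich
type.

Section 2 contains preliminaries. In Section 3 we prove a more precise
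inequality, Theorem \ref{key}, and deduce the two theorems from it. Section 4
treats theta divisors.

\section{Preliminaries}

Throughout this section, $n\geqslant1$ is fixed.

\subsection{Jets and analytic subgroups, after J. Ax}\label{jets}

We use the following form of \cite[Th.~1]{Ax}.

\begin{theor}[Ax]\label{ax}
Let $G$ be a commutative complex algebraic group, $\mathfrak b\subseteq\Lie G$ a
subspace and $\mathcal F\subseteq\mathfrak b$ an irreducible analytic germ at $0$.
Let $V$ be the Zariski closure of $\exp\mathcal F$ and $H$ the algebraic subgroup
generated by $V$. Then
\[
\dim(\Lie H+\mathfrak b)\leqslant\dim V+\dim\mathfrak b-\dim\mathcal F .
\]
\end{theor}

Put $\fo=\C[[\e]]$. An {\it extension} will be an $\fo$-algebra $\fO$ which is a
complete discrete valuation ring with uniformizer $\e$. Every subfield of $\fO$
containing $\C$ lies in a coefficient field $E$, so that $\fO=E[[\e]]$. The
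$\fo$-derivations of $\fO$ are then the sums $\sum_i\e^i\delta_i$, where the
$\delta_i$ are $\C$-derivations of $E$ acting on coefficients.

Let $\cA$ be a complex abelian variety and $\LL=\Lie\cA\otimes\fo$. A
{\it lattice} will be an $\fo$-module between $\e^n\LL$ and $\LL$. We keep the
same letter for its tensor product with an extension. For $v\in\LL$, let
$\partial_v$ be the corresponding invariant vector field. For $\xi\in\cA(\fO)$
and an $\fo$-derivation $\delta$ of $\fO$, the logarithmic derivative
$\delta\xi\in\LL$ is defined by $\delta(h(\xi))=(\partial_{\delta\xi}h)(\xi)$ for
all local functions $h$. It is additive in $\xi$, and
$\delta(\exp\eta)=\delta\eta$ for $\eta\in\e\LL$. Consider the $\fO$-module
\[
\cT(\xi)=\e^n\LL+\{\delta\xi:\delta\in\mathrm{Der}_{\fo}(\fO)\}.
\]

The group $J=J_n(\cA)$ is the product of $\cA$ and a vector group, and
$\Lie J=\LL/\e^n\LL$. Given a coefficient field $E$, the point $\xi$ defines an
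$E$-point of $J$. Let $Y\subseteq J$ be its Zariski closure over $\C$. The tangent
space $T_\xi Y\subseteq\Lie J\otimes E$ consists of the $\delta\xi$ with
$\delta\in\mathrm{Der}_\C(E)$.

\begin{lemma}\label{generic}
The formation of $\cT(\xi)$ commutes with enlarging $\fO$. After enlarging $\fO$
and choosing the coefficient field suitably, we have $\cT(\xi)/\e^n\LL=T_\xi Y$.
In particular, if $\xi$ lies modulo $\e^n$ on a closed subscheme
$\cX\subseteq\cA$, then $\len(\LL/\cT(\xi))\geqslant\ell_n(\cX)$.
\end{lemma}

\begin{proof}
Choose a transcendence basis $u_1,\dots,u_r$ of $\C(Y)\subseteq E$ and complete it
to one of $E$. Put $\partial_i=\partial/\partial u_i$. Then $\cT(\xi)$ is
generated modulo $\e^n$ by $\partial_1\xi,\dots,\partial_r\xi$. The same holds
over a larger extension, because it has a coefficient field containing $E$. This
proves the first assertion.

Put $u_{i0}=u_i$ and let $E'$ be obtained from $E$ by adjoining indeterminates
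$u_{ij}$ for $1\leqslant i\leqslant r$ and $0<j<n$. By Hensel's lemma, the
inclusion $E\to E'$ lifts uniquely to a $\C$-homomorphism $\rho:E\to E'[[\e]]$
which sends $u_i$ to $\sum_{j<n}u_{ij}\e^j$ and fixes the rest of the
transcendence basis. Extend it to $\fO$ by $\rho(\e)=\e$. We have
$(\partial/\partial u_{ij})\circ\rho=\e^j\rho\circ\partial_i$, as one checks on
the transcendence basis. So the derivations of $E'$ alone produce all of
$\cT(\rho\xi)$ modulo $\e^n$. This is the second assertion. The third follows,
since $Y\subseteq J_n(\cX)$.
\end{proof}

\begin{prop}\label{axstep}
Suppose that $\cA=A\times A'$ and put $\LL_A=\Lie A\otimes\fo$. Let
$\Lambda\subseteq\LL_A+\e\LL$ be a lattice. Suppose that the image of
$\cT(\xi)\cap\Lambda$ in $\LL/\e\LL$ has larger dimension than every proper
abelian subvariety of $A$. Then $\LL_A\subseteq\cT(\xi)+\Lambda$.
\end{prop}

\begin{proof}
By Lemma \ref{generic} and faithful flatness, we may assume that
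$\cT(\xi)/\e^n\LL=T_\xi Y$. Put $\mathfrak b=\Lambda/\e^n\LL\subseteq\Lie J$. On a
dense open subset of $Y$, the spaces $T_yY\cap\mathfrak b$ form a distribution of
constant rank. It is integrable, being defined by closed forms. For a general
$y\in Y(\C)$, write the germ of the leaf through $y$ as $y+\exp\mathcal F$ with
$\mathcal F\subseteq\mathfrak b$. Let $V$ and $H$ be as in Theorem \ref{ax}.

The Zariski tangent space $T_0V$ lies in $T_yY\cap\Lie H$. It therefore meets
$\mathfrak b$ in dimension at most $\dim\mathcal F$, and
\[
\dim(T_0V+\mathfrak b)\geqslant\dim V+\dim\mathfrak b-\dim\mathcal F
\geqslant\dim(\Lie H+\mathfrak b).
\]
Hence $\Lie H\subseteq T_0V+\mathfrak b\subseteq T_yY+\mathfrak b$.

The image of $H$ in $\cA$ is an abelian subvariety of $A$ whose Lie algebra
contains the image of $T_yY\cap\mathfrak b$. By hypothesis, it is $A$. A connected
subgroup of the product of an abelian variety and a vector group is itself a
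product, so $A\subseteq H$. Thus $\Lie A\subseteq T_yY+\mathfrak b$ for general
$y$, and hence at the generic point. Since $\cT(\xi)+\Lambda$ is an $\fO$-module,
it contains $\LL_A$.
\end{proof}

We shall produce elements of $\cT(\xi)+\Lambda$ by the following criterion.

\begin{lemma}\label{criterion}
Let $\Lambda\subseteq\e\LL$ be a lattice with basis $(e_i)$ and put
$\eta=\sum\eta_ie_i$, with indeterminates $\eta_i$. Let $U\subseteq\cA$ be an
affine open set with $\xi\in U(\fO)$, and let $v\in\LL\otimes\fO$. Suppose that
for every function $h$ on $U_\fo$ and every $j$, we have in $(\fO/\e^j)[\eta]$
\begin{equation}\label{impl}
h(\xi+\exp\eta)=0\quad\Longrightarrow\quad(\partial_vh)(\xi+\exp\eta)=0 .
\end{equation}
Then $v\in\cT(\xi)+\Lambda$.
\end{lemma}

\begin{proof}
Let $\fO'$ be the completion of the localization $\fO[\eta]_{(\e)}$ and put
$\xi'=\xi+\exp\eta\in U(\fO')$. By \eqref{impl}, the rule
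$h(\xi')\mapsto(\partial_vh)(\xi')$ is a well-defined $\fo$-derivation from the
ring $\fo[\xi']$ to $\fO'$, and it does not decrease valuations. By the quotient
rule, it extends to the discrete valuation ring
$\fO'\cap\mathrm{Frac}\,\fo[\xi']$, and then by continuity to the completion
$E_1[[\e]]$ of that ring. Choose a coefficient field of $\fO'$ containing $E_1$.
Derivations extend along field extensions in characteristic zero, so we obtain an
$\fo$-derivation $\delta$ of $\fO'$ with $\delta\xi'=v$. Then
$v=\delta\xi+\delta\eta$ lies in $(\cT(\xi)+\Lambda)\otimes\fO'$ by Lemma
\ref{generic}. We conclude by faithful flatness.
\end{proof}

\subsection{Curves in formal groups, after P. Cartier}

Here $p>2$ is fixed and $A$ is an abelian scheme of relative dimension $g$ over
$W$, with formal group $\widehat A$ and Lie algebra $L$. We write $\sigma$ for the
Frobenius of any ring of Witt vectors. For $m\geqslant1$, put
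\[
\cA_m=A\times A^\sigma\times\dots\times A^{\sigma^{m-1}},\qquad \LL_m=\Lie\cA_m .
\]
We regard $L$ as the first summand of $\LL_m$.

Let $\Omega\supseteq k$ be an algebraically closed field. Put
\[
R=\bigcup_i\Omega[[t^{1/p^i}]],\qquad \widetilde R=\bigcup_iW(\Omega)[[t^{1/p^i}]].
\]
The ring $R$ is perfect, so $\widetilde R/p^j=W_j(R)$, with $\sigma(t)=t^p$.
Points of $\widehat A$ with values in $R$ or $\widetilde R$ are understood to have
no constant term. The logarithm identifies the kernel of
$\widehat A(\widetilde R)\to\widehat A(R)$ with the series without constant term
in $pL\otimes\widetilde R$.

Put $q=p^{2gn}$. The kernel of $p^{n-1}$ on $\widehat A_k$ is finite and connected
of order at most $q$, so the $q$-th power Frobenius factors through $p^{n-1}$.
Hence every $w\in\widehat A(\Omega[[t]])$ is of the form $p^{n-1}u$ for a unique
$u\in\widehat A(R)$, and $u$ is a series in $t^{1/q}$.

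\begin{prop}\label{lattices}
Let $B\subseteq A_k$ be an abelian subvariety of dimension $b$. There are
$W$-modules $p^n\LL_m\subseteq\Lambda_{m,1}\subseteq\Lambda_{m,0}\subseteq\LL_m$,
for $m\geqslant1$, with the following properties.
\begin{itemize}
\item[\rm(1)] $\Lambda_{m,1}\subseteq p\LL_m$ and
$\Lambda_{m,0}\subseteq L+p\LL_m$.
\item[\rm(2)] $\len(\Lambda_{m,0}/\Lambda_{m,1})\leqslant b$ and
$\len(\Lambda_{m,1}/p^n\LL_m)\leqslant2g^2n$.
\item[\rm(3)] For $m\geqslant2$, the projection of $\Lambda_{m,0}$ to the last
$m-1$ summands is $\sigma(\Lambda_{m-1,1})$.
\item[\rm(4)] Let $w\in\widehat B(\Omega[[t]])$. Write $w=p^{n-1}u$ and let
$\tilde u\in\widehat A(\widetilde R)$ lift $u$. Then
\[
\big(\sigma^i(p^{n-1}\tilde u)\big)_{0\leqslant i<m}=Q+\exp\eta',
\]
where $\eta'\in\Lambda_{m,1}\otimes\widetilde R$ and
$Q\in\widehat\cA_m(W(\Omega)[[t]])$. The tangent vector $Q'(0)$ lies in
$\Lambda_{m,0}\otimes W(\Omega)$ and reduces to $(w'(0),0,\dots,0)$.
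\end{itemize}
\end{prop}

\begin{proof}
For $w=p^{n-1}u\in\widehat A(\Omega[[t]])$, put
\[
\lambda(w)=p^{n-1}\log\tilde u\pmod{p^nL}.
\]
This is a series in $t^{1/q}$ with coefficients in
$(L[1/p]/p^nL)\otimes W(\Omega)$, independent of the lift. The map $\lambda$ is
additive and $t$-adically continuous. It transforms the substitution
$t\mapsto\beta t^r$, for $\beta\in\Omega$, into
$t^\alpha\mapsto[\beta]^\alpha t^{r\alpha}$. If
$\tilde w\in\widehat A(W(\Omega)[[t]])$ lifts $w$, then
$\lambda(w)\equiv\log\tilde w$ modulo $pL$. Hence:

($*$) the coefficients of $\lambda(w)$ at non-integral exponents lie in
$pL\otimes W(\Omega)$, and the coefficient of $t$ is integral and reduces to
$w'(0)$.

Choose $\gamma_1,\dots,\gamma_b\in\widehat B(k[[t]])$ whose tangent vectors form a
basis of $\Lie B$. Apply to them Cartier's projector \cite{Ca}
\[
\gamma\longmapsto\sum_{p\nmid r}\frac{\mathrm{M\ddot ob}(r)}r
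\sum_{\zeta^r=1}\gamma(\zeta t),
\]
where $\mathrm{M\ddot ob}$ is the M\"obius function. The inner sum is a series in
$t^r$, so the outer sum converges and the tangent vector is unchanged. The effect
on $\lambda(\gamma)$ is to delete the exponents which are not powers of $p$. We
may thus assume that
\[
\lambda(\gamma_s)=\sum_{j\leqslant2gn}c_{s,j}\,t^{p^{-j}} .
\]
Set $c_{s,j}=0$ for $j>2gn$, and for $e\geqslant0$ define
\[
\mathbf c_{s,j}=(\sigma^ic_{s,j+i})_{0\leqslant i<m},\qquad
\Lambda_{m,e}=p^n\LL_m+\sum_s\sum_{j\geqslant e}W\mathbf c_{s,j}.
\]
Property (3) is immediate, and (1) follows from ($*$).

By successive approximation, every $w\in\widehat B(\Omega[[t]])$ is a sum
$\sum_{r\geqslant1}\sum_s\gamma_s(\beta_{rs}t^r)$. Then
\begin{equation}\label{expansion}
\big(\sigma^i\lambda(w)\big)_{0\leqslant i<m}
=\sum_{r,s,j}[\beta_{rs}]^{p^{-j}}\,\mathbf c_{s,j}\,t^{rp^{-j}} .
\end{equation}
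Take $w=p\gamma_s$. This is a series in $t^p$, so only indices $r$ divisible by
$p$ occur. Comparing coefficients of $t^{p^{-e}}$ gives
$p\,\mathbf c_{s,e}\in\Lambda_{m,e+1}$. So $\Lambda_{m,e}/\Lambda_{m,e+1}$ has
length at most $b$. As $\Lambda_{m,2gn+1}=p^n\LL_m$, we obtain (2).

For (4), let $P$ be the left-hand side and let $\eta'$ be the part of $\log P$ with
non-integral exponents. In \eqref{expansion}, a non-integral exponent requires
$j\geqslant1$, so $\eta'\in\Lambda_{m,1}\otimes\widetilde R$. By (1), the point
$Q=P-\exp\eta'$ has integral coefficients. Its logarithm is a series in $t$, hence
so is $Q$. Finally $Q'(0)$ is the coefficient of $t$ in $\log P$. The exponent $1$
requires $j\geqslant0$, so $Q'(0)\in\Lambda_{m,0}\otimes W(\Omega)$. Its reduction
is given by ($*$).
\end{proof}

\subsection{The Greenberg transform and the limit $p\to\infty$}\label{limit}

We return to the notation of the introduction. The Greenberg transform
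$\Gr_n(X)$ is a $k$-scheme of finite type with $\Gr_n(X)(\Omega)=X(W_n(\Omega))$
for every perfect field $\Omega\supseteq k$ (see \cite{Gr}). It is closed in
$\Gr_n(A)$. The latter is a smooth connected group of dimension $ng$, an extension
of $A_k$ by a smooth group killed by $p^{n-1}$. Multiplication by $p^{n-1}$
therefore induces a finite homomorphism
\[
\tau:A_k\to\Gr_n(A),\qquad\text{and}\qquad Z_n(a)=\tau^{-1}(\Gr_n(X)-a).
\]

Consider an infinite set of primes, each with a homomorphism $\cO\to W$, and a
non-principal ultrafilter $\omega$ on this set. The ring
$\varprojlim_j\prod_\omega W_j$ is a complete discrete valuation ring with
uniformizer $\e=(p)_p$. It contains $K$, and its residue field is algebraically
closed with the cardinality of the continuum. We identify it with
$\fo=\C[[\e]]$, in such a way that $K\subseteq\C$. Given algebraically closed
fields $\Omega\supseteq k$, one for each $p$, the ring
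$\fO=\varprojlim_j\prod_\omega W_j(\Omega)$ is an extension in the sense of
\S\ref{jets}. Frobenius acts on it as an automorphism $\sigma$ preserving $\fo$
and $\e$.

\begin{lemma}\label{greenberg}
For large $p$, we have $\dim\Gr_n(X)=\dim J_n(X)$.
\end{lemma}

\begin{proof}
We may replace $X$ by an affine open subset, embedded in $\mathbb A^r$. A
constructible set $S\subseteq k^r$ has dimension at least $d$ if and only if, for
some coordinate projection $\pi$ onto $k^d$, some $d+1$ translates of $\pi(S)$
cover $k^d$. This is a first-order condition on $S$.

Each fibre of $W_j^r\to W_{j-1}^r$ is identified with $k^r$ by a Zariski
homeomorphism $z\mapsto\tilde s+p^{j-1}z$. For constructible $S\subseteq W_j^r$,
we have
\[
\dim S=\max_d\big(d+\dim\{s\in W_{j-1}^r:\dim S_s\geqslant d\}\big).
\]
By induction, the condition $\dim\Gr_n(X)\geqslant D$ is a first-order sentence
about the $\cO$-algebra $W_n$ and its element $p$, and this sentence does not
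depend on $p$. For $\C[\e]/\e^n$ and $\e$, the same sentence says that
$\dim J_n(X)\geqslant D$. The lemma follows from \L o\'s's theorem.
\end{proof}

\subsection{Points of order prime to $p$, after G. Anderson and R. Indik}

The next lemma is a variant of results of \cite{AI} and \cite{Po}.

\begin{lemma}\label{primetop}
Let $Z\subseteq A_k$ be an irreducible closed subvariety such that $Z-Z$ generates
$A_k$. Then the points of order prime to $p$ are Zariski dense in $Z$.
\end{lemma}

\begin{proof}
Let $V$ be the smooth locus of $Z$. For some $r$, the sum map $V^r\to A_k$ is
dominant. If $V\to A_k$ lifts through an \'etale isogeny $G\to A_k$, so does the
sum map, and this bounds the degree of the isogeny. Choose such an isogeny of
maximal degree and regard $V$ as a subvariety of $G$. It suffices to prove the
assertion in $G$. The inverse image of $V$ under any \'etale isogeny $G'\to G$ is
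irreducible. Otherwise $V$ would lift to the quotient of $G'$ by the stabilizer of
a component, contrary to maximality.

Choose a finite field $\F$ over which $V$ and $G$ are defined, and write
$G(\F)=S\times S'$ with $S$ the Sylow $p$-subgroup. Lang's isogeny
$\mathrm{Frob}-1$ induces an \'etale isogeny $\psi:G/S'\to G$ with kernel $S$. Let
$\F'/\F$ be an extension of large prime degree $l$. Frobenius acts on
$G(k)[p^\infty]$ through a group $\mathrm{GL}_f(\Z_p)$ whose pro-order is prime to
$l$. So $S$ is also the Sylow $p$-subgroup of $G(\F')$. Isogenous varieties have
the same number of points, so $\psi((G/S')(\F'))$ has index $\#S$ in $G(\F')$. It
therefore consists of points of order prime to $p$. By the Lang--Weil estimate,
every dense open subset of $\psi^{-1}(V)$ has an $\F'$-point once $l$ is large.
\end{proof}

\section{Proof of \ref{main} and \ref{dim}}

Both theorems follow from the next one.

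\begin{theor}\label{key}
Fix $n\geqslant1$. For large $p$, the following holds. Let $a\in A(W)$ and let
$Z\subseteq Z_n(a)$ be an irreducible closed subvariety of dimension $d>g'$. Let
$b$ be the dimension of the abelian subvariety $B\subseteq A_k$ generated by
$Z-Z$. Then
\[
d+\ell_n(X)\leqslant b .
\]
\end{theor}

\begin{proof}
We may assume that $K$ is Galois over $\Q$. Suppose that there are
counterexamples for infinitely many $p$. Passing to a subset, we may assume that
$d$, $b$ and the automorphism of $K$ induced by $\sigma$ do not depend on $p$. For
each $m$, the schemes $\cA_m$ and
$\cX_m=X\times X^\sigma\times\dots\times X^{\sigma^{m-1}}$ then come from fixed
schemes over $\cO$.

{\it Step 1: moving the generic point of $Z$.} Fix $p$ and $m$, and let
$\Lambda_{m,0}$, $\Lambda_{m,1}$ be attached to $B$ by Proposition
\ref{lattices}. Let $\Omega$ be an algebraic closure of $k(Z)$, let
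$y\in Z(\Omega)$ be the generic point and let $\tilde y\in A(W(\Omega))$ be a lift,
the same for all $m$. Put
\[
x=a+p^{n-1}\tilde y,\qquad x_m=(x,\sigma x,\dots,\sigma^{m-1}x)\in\cA_m(W(\Omega)).
\]
Modulo $p^n$, the point $x_m$ lies on $\cX_m$.

Put $z=p^{n-1}y$. The field $F=k(z)$ has transcendence degree $d$ and algebraic
closure $\Omega$. Choose a separating transcendence basis $f_1,\dots,f_d$ of $F$.
For $1\leqslant r\leqslant d$, the substitution $f_r\mapsto f_r+t$, with the other
$f_i$ fixed, extends by Hensel's lemma to a homomorphism
$F^{\rm sep}\to F^{\rm sep}[[t]]$ which is the identity at $t=0$. Passing to
perfections, we get a $k$-homomorphism $\theta_r:\Omega\to R$. We use the same
letter for the induced map $W(\Omega)\to W(R)$, which is $W$-linear and commutes
with $\sigma$.

The points $w_r=\theta_r(z)-z$ lie in $\widehat B(\Omega[[t]])$. Their tangent
vectors $w_r'(0)=\partial z/\partial f_r$ are linearly independent. We have
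$w_r=p^{n-1}u_r$ with $u_r=\theta_r(y)-y\in\widehat A(R)$. If
$\tilde u_r\in\widehat A(\widetilde R)$ lifts $u_r$, then
$\theta_r(\tilde y)-\tilde y\equiv\tilde u_r$ modulo $p$, and so
\[
\theta_r(x)-x\equiv p^{n-1}\tilde u_r\pmod{p^n}.
\]
Proposition \ref{lattices}(4) now gives
\begin{equation}\label{move}
\theta_r(x_m)=x_m+Q_r+\exp\eta_r',\qquad\eta'_r\in\Lambda_{m,1}\otimes W(R),
\end{equation}
with $Q_r\in\widehat\cA_m(W(\Omega)[[t]])$. The $d$ vectors $v_r=Q_r'(0)$ lie in
$\Lambda_{m,0}\otimes W(\Omega)$ and are linearly independent modulo $p$.

{\it Step 2: removing the fractional exponents.} Let $\eta=\sum\eta_ie_i$, where
$(e_i)$ is a $W$-basis of $\Lambda_{m,1}$ and the $\eta_i$ are indeterminates. Let
$U$ be a member of a fixed finite affine cover of $\cA_m$ over $\cO$ which contains
$x_m$. Let $h$ be a function on $U_W$, and suppose that
\[
h(x_m+\exp\eta)=0\quad\text{in }W_j(\Omega)[\eta].
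\]
Apply $\theta_r$ to the coefficients. Since $h$ and the $e_i$ are defined over
$W$, we get $h(\theta_r(x_m)+\exp\eta)=0$ in $W_j(R)[\eta]$. Substitute
$\eta-\eta_r'$ for $\eta$. By \eqref{move}, we find
$h(x_m+Q_r+\exp\eta)=0$. This identity takes place in the subring
$W_j(\Omega)[[t]][\eta]$. Taking the coefficient of $t$, we obtain
\[
(\partial_{v_r}h)(x_m+\exp\eta)=0\quad\text{in }W_j(\Omega)[\eta].
\]

{\it Step 3: passing to the limit.} Form $\fo$ and $\fO$ as in \S\ref{limit}. The
objects above give a point $x_m\in\cA_m(\fO)$, lattices
$\Lambda_{m,1}\subseteq\Lambda_{m,0}$ and vectors $v_r\in\Lambda_{m,0}\otimes\fO$.
Properties (1)--(3) of Proposition \ref{lattices} persist, with $\e$ in place of
$p$. For fixed $j$ and $p>j$, the point $\exp\eta$ is given modulo $p^j$ by the
terms of degree less than $j$ of the exponential series. So the identities of
Step 2 involve a bounded number of coefficients, and \L o\'s's theorem yields
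\eqref{impl}. Writing $\cT_m=\cT(x_m)$, we deduce from Lemma \ref{criterion} that
\[
v_r\in\Lambda_{m,0}\cap(\cT_m+\Lambda_{m,1})=(\Lambda_{m,0}\cap\cT_m)+\Lambda_{m,1}.
\]
Since $\Lambda_{m,1}\subseteq\e\LL_m$, the image of $\Lambda_{m,0}\cap\cT_m$ in
$\LL_m/\e\LL_m$ has dimension at least $d$. This has two consequences. First, by
property (2),
\begin{equation}\label{drop}
\len\frac{\cT_m+\Lambda_{m,0}}{\cT_m+\Lambda_{m,1}}
=\len\frac{\Lambda_{m,0}}{(\Lambda_{m,0}\cap\cT_m)+\Lambda_{m,1}}\leqslant b-d .
\end{equation}
Second, as $d>g'$, Proposition \ref{axstep} shows that $\cT_m+\Lambda_{m,0}$
contains the first summand of $\LL_m$.

{\it Step 4: counting.} Put $\nu_0=0$ and
\[
\nu_m=\len\big(\LL_m/(\cT_m+\Lambda_{m,1})\big).
\]
Since $\cT_m+\Lambda_{m,0}$ contains the first summand, its colength is that of
its projection to the other summands. The projection of $x_m$ to the other factors
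is $\sigma x_{m-1}$, so $\cT_m$ projects onto
$\cT(\sigma x_{m-1})=\sigma\cT_{m-1}$. By property (3), $\Lambda_{m,0}$ projects
onto $\sigma\Lambda_{m-1,1}$. Hence $\cT_m+\Lambda_{m,0}$ has colength
$\nu_{m-1}$. Now \eqref{drop} gives $\nu_m\leqslant\nu_{m-1}+b-d$, and so
\[
\nu_m\leqslant m(b-d).
\]
On the other hand, Lemma \ref{generic} shows that $\cT_m$ has colength at least
$\ell_n(\cX_m)=m\,\ell_n(X)$. By property (2),
\[
\nu_m\geqslant m\,\ell_n(X)-2g^2n .
\]
Taking $m>2g^2n$, we get $\ell_n(X)\leqslant b-d$. This contradicts the choice of
the counterexamples.
\end{proof}

{\it Proof of Theorem \ref{dim}.} Assertion (a) follows from Theorem \ref{key},
since $b\leqslant g$.

For (b), consider the quotient map
\[
\pi:\Gr_n(A)\to\Gr_n(A)/\tau(A_k).
\]
It is proper, because $\tau(A_k)$ is an abelian variety. Its target is irreducible
of dimension $(n-1)g$. The fibre of $\pi|_{\Gr_n(X)}$ over $\pi(a)$ is
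$a+\tau(Z_n(a))$. By (a), all these fibres have dimension at most $g-\ell_n$. By
Lemma \ref{greenberg}, $\Gr_n(X)$ has an irreducible component of dimension
$ng-\ell_n$. The image of this component is closed and has dimension at least
$(n-1)g$, so it is the whole target. Every fibre is therefore non-empty, of
dimension at least $g-\ell_n$. As $\tau$ is finite, (b) follows.

For (c), recall that reduction is a bijection between the points of order prime to
$p$ of $A(W)$ and of $A(k)$. Such a point $T$ is uniquely of the form $p^{n-1}T'$
with $T'$ of order prime to $p$, and $v_p(T,X)\geqslant n$ if and only if $T'$
reduces into $Z_n(0)$. Let $Z$ be a component of $Z_n(0)$ of dimension
$g-\ell_n>g'$. Theorem \ref{key} gives $b=g$ for this component. By Lemma
\ref{primetop}, the points of order prime to $p$ are dense in $Z$. Multiplication
by $p^{n-1}$ is finite, so (c) follows. \qed

{\it Proof of Theorem \ref{main}.} Here $g'=0$. Put $\mu=\mu(X)$. Since
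$\ell_{\mu+1}\geqslant g$, all the sets $Z_{\mu+1}(a)$ are finite. Let $\Gamma$ be
the torsion subgroup of $A(W)$. It embeds in $(\Q/\Z)^{2g}$, so
$\Gamma/p^\mu\Gamma$ is finite. Letting $a$ run through a set of representatives,
we see that the points $T\in\Gamma$ with $v_p(T,X)>\mu$ have only finitely many
reductions. Reduction is injective on $\Gamma$ because $p>2$. This proves the
first assertion.

Infinitely many points of order prime to $p$ satisfy $v_p(T,X)\geqslant\mu$. This
is trivial if $\mu=0$, and otherwise it is Theorem \ref{dim}(c) with $n=\mu$. By
the first assertion, all but finitely many of them satisfy $v_p(T,X)=\mu$. \qed

\section{Theta divisors and the curves $y^2+y=x^l$}

Let $\Theta$ be a theta divisor of a principal polarization of $A$. It may be very
singular, but the pair $(A,\Theta)$ is log canonical by a theorem of Koll\'ar
\cite[Th.~17.13]{Ko}. Musta\c t\u a's theorem then gives
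$\ell_n(\Theta)\geqslant n$. The jets through smooth points give the opposite
inequality, so $\ell_n(\Theta)=n$. Theorems \ref{main} and \ref{dim} yield the
following.

\begin{cor}\label{theta}
Let $(A,\Theta)$ be a geometrically simple principally polarized abelian variety
of dimension $g$ over a number field, and let $p$ be large.
\begin{itemize}
\item[\rm(a)] Only finitely many torsion points of $A(W)$ lie on $\Theta$ modulo
$p^g$.
\item[\rm(b)] For $1\leqslant n<g$, the points of order prime to $p$ which lie on
$\Theta$ modulo $p^n$ have reductions dense in a closed set of dimension $g-n$.
\item[\rm(c)] $A(W_g)=\Theta(W_g)+p^{g-1}A(W_g)$.
\end{itemize}
\end{cor}

For example, let $l\geqslant5$ be prime and let $C$ be the smooth projective curve
with affine equation $y^2+y=x^l$, of genus $g=(l-1)/2$. The case $l=5$ is the
example of \cite{Ro1}. The Jacobian of $C$ has complex multiplication by
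$\Q(\zeta_l)$ with the primitive type $\{1,\dots,g\}$, so it is geometrically
simple \cite[\S8.4]{Sh}. Embed $C$ in it by means of the point at infinity, and let
$\Theta$ be the sum of $g-1$ copies of $C$. Then
\[
\mu(C)=1,\qquad\mu(\Theta)=\frac{l-3}2 .
\]
For every large $p$, the smallest distance attained by infinitely many unramified
torsion points is thus $p^{-1}$ for the curve and $p^{-(l-3)/2}$ for its theta
divisor. This holds alike for $p\equiv1\pmod l$, where the reduction is ordinary,
and for $p\equiv-1\pmod l$, where it is isogenous to a power of a supersingular
elliptic curve.

\end{document}
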